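\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{dfn}{Definition}[section]
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{rem}[dfn]{Remark}
\newtheorem{ques}[dfn]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\pd}{\operatorname{pd}}

\begin{document}

\title{Hyperbolic Volume and the Logarithmic Complexity of 3-Manifold Groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The volume of a hyperbolic 3-manifold or 3-orbifold is at most $3\pi$ times the sum of the logarithms of the lengths of the relators in any presentation of its group. The same holds relative to elementary subgroups, and then the least such sum is comparable to the volume. The bounds of Cooper and of Delzant and Potyagailo are linear in these lengths. The logarithmic growth is optimal.
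\end{abstract}

\section{Introduction.}

\noindent{\bf Volume and the length of relations.}
By Mostow rigidity, the volume of a finite volume hyperbolic 3-manifold $M$ depends only on $\pi_1(M)$, and one would like to estimate it from generators and relations. The basic estimate is due to D.~Cooper \cite{C}. If $M$ is closed and $R_1,\dots,R_r$ are the relators of a presentation of $\pi_1(M)$, each of length at least 2, then
$$\Vol(M)\le \pi\sum_{i=1}^r(|R_i|-2).\eqno(C)$$
The proof cuts each relator into geodesic triangles, which have area at most $\pi$. Work of I.~Agol and Y.~Liu \cite{AL} extends $(C)$ to cusped manifolds. There is no converse, because Dehn filling produces infinitely many groups with bounded volume. T.~Delzant and L.~Potyagailo \cite{DP} obtained a two-sided estimate by working relative to elementary subgroups. We recall the invariant that they use, together with a variant of it.

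A {\it lattice} is a discrete subgroup $G<\Isom(\Hy)$ for which $\Vol(G):=\Vol(\Hy/G)$ is finite. Torsion is allowed. A subgroup is {\it elementary} if it is virtually abelian. A {\it $G$-polyhedron} is a connected 2-dimensional cell complex $P$ whose faces are attached along closed edge paths, with a combinatorial action of $G$ having finitely many orbits of cells. The perimeter of a face $f$ is denoted by $|f|$.

\begin{dfn}
Let $\E$ be a family of subgroups of $G$, and consider the simply connected $G$-polyhedra with all vertex stabilizers in $\E$.
\begin{itemize}
\item[i)] {\rm (\cite{De,DP})} $T(G,\E)$ is the least number of orbits of faces of such a polyhedron whose faces are triangles.
\item[ii)] The {\bf logarithmic complexity} $L(G,\E)$ is the least value of
$$\sum_{f\in P/G}\log|f|$$
over all such polyhedra $P$, with faces of arbitrary perimeter.
\end{itemize}
\end{dfn}

Let $E$ be the family of all elementary subgroups of $G$. For $\mu>0$, let $E_\mu$ consist of the finite subgroups together with the elementary subgroups that contain a parabolic element, a loxodromic element of translation length less than $\mu$, or a rotation of order at least 7. For torsion-free $G$, and $\mu$ the Margulis constant, Theorems A and B of \cite{DP} state that
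$$C^{-1}\,T(G,E_\mu)\le \Vol(G)\le \pi\, T(G,E)\eqno(DP)$$
with a universal constant $C$.

Several related results have appeared since. K.~Yoshida \cite{Y} compared the volume with a stable version of $T$. N.~Lazarovich \cite{La} compared covolume with the number of cells of a classifying space for hyperbolic groups; see \cite{LRS} for the relative case. P.~Shalen \cite{Sh} showed that a single relation between two noncommuting elements of $\pi_1(M)$ gives a bound on $\Vol(M)$, linear in the length of the relation. In all these results a relation of length $n$ costs a multiple of $n$. We show that it costs only a multiple of $\log n$.

\bigskip

\noindent{\bf Main Results.}

\begin{thmA}
For every $\mu>0$ there is a constant $C$ such that every lattice $G<\Isom(\Hy)$ satisfies
$$C^{-1}\,T(G,E_\mu)\le \Vol(G)\le 3\pi\, L(G,E).\eqno(*)$$
\end{thmA}

\noindent The main point is the inequality on the right. We have
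$$L(G,E)\le L(G,E_\mu)\le \log 3\cdot T(G,E_\mu),$$
so Theorem A contains Theorem A of \cite{DP}. Cutting a face of perimeter $n$ into triangles produces $n-2$ of them. The next corollary says that, after changing the polyhedron, a multiple of $\log n$ is enough.

\begin{cor}
The invariants $L(G,E)$, $L(G,E_\mu)$, $T(G,E)$ and $T(G,E_\mu)$ are all comparable to $\Vol(G)$, with constants depending only on $\mu$. If $R_1,\dots,R_r$ are the relators of any presentation of $G$, then
$$T(G,E_\mu)\le 3\pi C\sum_{i=1}^r\log|R_i|.$$
\end{cor}

\begin{proof}
The first statement follows from $(*)$ and the obvious inequalities between the four invariants. For the second, estimate $L(G,E)$ using the universal cover of the presentation complex.
\end{proof}

The right side of $(*)$ follows from a more precise result, in which only some of the faces are counted and $P$ need not be simply connected. Put
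$$\beta(P)=\sum_{e\in P^{1}/G}\frac1{|G_e|}-\sum_{v\in P^{0}/G}\frac1{|G_v|},$$
where the sums run over orbits of edges and of vertices, $G_e$ and $G_v$ are the stabilizers, and $1/\infty=0$. We call $P$ {\it full} if its first $\ell^2$-Betti number vanishes. This is spelled out in Definition \ref{full}.

\begin{thmB}[Logarithmic Cooper inequality]
Let $G$ be a lattice and $P$ a $G$-polyhedron with elementary vertex stabilizers. Suppose that $P$ is full; this is the case whenever $H_1(P;\Z)=0$. Let $n_1\ge\dots\ge n_r$ be the perimeters of the orbits of faces, and let $b=\lceil\beta(P)\rceil$. Then $b\le r$ and
$$\Vol(G)\le 3\pi\,(\log n_1+\dots+\log n_b).\eqno(**)$$
\end{thmB}

\begin{cor}\label{pres}
Let $G=\langle x_1,\dots,x_d\mid R_1,\dots,R_r\rangle$ be a lattice, where $|R_1|\ge\dots\ge|R_r|\ge1$. Then
$$\Vol(G)\le 3\pi\,(\log|R_1|+\dots+\log|R_{d-1}|).$$
In particular $|R_1|\ge\exp\bigl(\Vol(G)/(3\pi(d-1))\bigr)$, however many relators there are.
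\end{cor}

\begin{proof}
The universal cover of the presentation complex has $\beta=d-1$.
\end{proof}

The weak hypothesis in Theorem B lets us treat a single relation. This gives a logarithmic form of Shalen's bound, which moreover does not depend on the exponents.

\begin{cor}\label{two}
Let $M$ be an orientable hyperbolic 3-manifold of finite volume, and let $x,y\in\pi_1(M)$ be noncommuting elements. If
$$x^{a_1}y^{b_1}\cdots x^{a_k}y^{b_k}=1$$
with $k\ge1$ and all exponents nonzero, then $2k\ge \exp\bigl(\Vol(M)/3\pi\bigr)$.
\end{cor}

Finally, the logarithm cannot be replaced by a function of slower growth. Let $v_3=1.0149\ldots$ be the volume of the regular ideal tetrahedron, and let $\phi=(1+\sqrt5)/2$.

\begin{thmC}
Let $w$ be a nondecreasing function such that $\Vol(G)\le\sum_i w(|R_i|)$ for every finite presentation of every torsion-free lattice. Then
$$\liminf_{n\to\infty}\frac{w(n)}{\log n}\ \ge\ \frac{2v_3}{\log\phi}=4.218\ldots$$
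\end{thmC}

\noindent So the constant $3\pi$ is optimal up to a factor smaller than $2.24$. We have not been able to close this gap. For short relators $(C)$ remains the better estimate, since $3\pi\log n<\pi(n-2)$ only from $n=9$ on.

\medskip

Our proof replaces areas by determinants. W.~L\"uck and T.~Schick \cite{LS} proved that the $\ell^2$-torsion of $M$ is $-\Vol(M)/6\pi$. For presentations coming from a spine or a Heegaard splitting, it is known that this torsion is computed by the Fuglede--Kadison determinant of a Fox matrix; see \cite{L1}, \cite[Theorem 3.9]{Le} and \cite{BA}. Hadamard's inequality can be applied directly to such a matrix. An arbitrary presentation has no geometric meaning and may have many redundant relators. What we add is that {\it any} maximal independent family of relations, relative to any elementary subgroups, has determinant at least $e^{\Vol/6\pi}$ (Proposition \ref{key}). To prove this we treat $\ell^2$-torsion as an additive invariant of modules, as H.~Li and A.~Thom \cite{LT} do for amenable groups.

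Section 2 collects the facts about $\ell^2$-torsion that we need. Theorem B and Corollary \ref{two} are proved in Section 3, and Theorems A and C in Section 4. Section 5 contains some remarks and open questions.

\section{Preliminary results.}

In this section, except in Definition \ref{full}, $G$ is a torsion-free lattice that preserves orientation. All nontrivial elements of an elementary subgroup $H\ne1$ have the same set $\Fix(H)$ of fixed points in $\partial\Hy$. The stabilizer of $\Fix(H)$ in $G$ is isomorphic to $\Z$ or $\Z^2$.

Modules are left $\Z G$-modules, and matrices act on row vectors from the right. Dimensions of Hilbert $G$-modules are von Neumann dimensions. The {\it span} of a family of vectors in $\Z G^m$ is the smallest closed $G$-invariant subspace of $\ell^2(G)^m$ containing them, and their {\it rank} is its dimension. The Fuglede--Kadison determinant of a matrix $A$ over $\mathbb{C}G$ is defined by
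$$\log\det A=\frac12\int_{(0,\infty)}\log x\;d\nu(x),$$
where $\nu$ is the spectral measure of $AA^*$ with respect to the von Neumann trace. Our general reference is \cite{L2}. We use three published results.

\begin{itemize}
\item[(F1)] The rank of a finite family of vectors in $\Z G^m$ is an integer. This is the Atiyah conjecture for $G$. It follows from a theorem of P.~Linnell and the virtual fibering theorem; see \cite[Theorem 3.2]{FL}.
\item[(F2)] Every matrix $A$ over $\Z G$ has $\det A\ge1$. This holds because $G$ is residually finite \cite[Theorem 13.3]{L2}.
\item[(F3)] The cellular $\Z G$-chain complex of the universal cover of a compact core of $\Hy/G$ has vanishing $\ell^2$-homology, and its $\ell^2$-torsion is $-\Vol(G)/6\pi$ \cite{LS}.
\end{itemize}

\begin{dfn}
A module $N$ is {\bf acyclic} if it has a resolution
$$0\longrightarrow F_k\stackrel{d_k}{\longrightarrow}\cdots\stackrel{d_1}{\longrightarrow}F_0\longrightarrow N\longrightarrow0$$
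by finitely generated free modules such that $\ell^2(G)\otimes_{\Z G}F_*$ has zero reduced homology in all degrees. In that case we put
$$\rho(N)=\sum_{p\ge1}(-1)^{p+1}\log\det d_p .$$
\end{dfn}

The number $\rho(N)$ is the $\ell^2$-torsion of $F_*$, with the sign convention of (F3). By (F2), all the determinants are positive, and invertible matrices over $\Z G$ have determinant 1. Any two free resolutions of $N$ are chain homotopy equivalent. Hence neither the vanishing of the homology nor the value $\rho(N)$ depends on the finite free resolution or on its bases \cite[Theorem 3.35 and Lemma 13.6]{L2}.

We write $\pd$ for projective dimension. Recall that an exact sequence $0\to N'\to N\to N''\to0$ gives
$$\pd N'\le\max\{\pd N,\ \pd N''-1\}.\eqno(1)$$

\begin{lem}\label{add}
\begin{itemize}
\item[i)] If two terms of an exact sequence $0\to N'\to N\to N''\to0$ are acyclic, then so is the third, and $\rho(N)=\rho(N')+\rho(N'')$.
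\item[ii)] If $N$ is acyclic and $\pd N\le1$, then $\rho(N)\ge0$.
\end{itemize}
\end{lem}

\begin{proof}
i) We first check that the third module has a finite free resolution. For $N$ use the horseshoe lemma, and for $N''$ a mapping cone. For $N'$, lift $N\to N''$ to a map of resolutions and let $D_*$ be its cone. The only homology of $D_*$ is $N'$, in degree 1. So $D_1\to D_0$ is onto, and its kernel $K$ satisfies $K\oplus D_0\cong D_1$. Then
$$\cdots\to D_3\to D_2\oplus D_0\to K\oplus D_0$$
is a finite free resolution of $N'$.

Now the horseshoe lemma gives an exact sequence $0\to F'_*\to F_*\to F''_*\to0$ of finite free resolutions, in which the basis of $F_*$ is the union of the other two. The claim follows from the weakly exact homology sequence and the sum formula for $\ell^2$-torsion \cite[Theorems 1.21 and 3.35]{L2}.

ii) In a finite free resolution of $N$, the kernel of $F_0\to N$ is projective. It has a finite free resolution, so it is finitely generated and stably free. Adding the same free module to this kernel and to $F_0$ gives a finite free resolution of length one. Its only differential $d$ satisfies $\rho(N)=\log\det d$, which is nonnegative by (F2).
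\end{proof}

For a nonempty $G$-set $S$, let $I_S$ be the kernel of the augmentation $\Z[S]\to\Z$.

\begin{lem}\label{IS}
Suppose that $S$ has finitely many orbits and that every stabilizer is isomorphic to $\Z$ or $\Z^2$. Then $I_S$ is acyclic, $\pd I_S\le2$, and $\rho(I_S)=\Vol(G)/6\pi$.
\end{lem}

\begin{proof}
For $g\neq1$ we have the resolution
$$0\longrightarrow\Z G\stackrel{g-1}{\longrightarrow}\Z G\longrightarrow\Z[G/\langle g\rangle]\longrightarrow0 .$$
The operator $g-1$ is injective on $\ell^2(G)$. Its determinant is the Mahler measure of $z-1$, which equals 1. So $\Z[G/\langle g\rangle]$ is acyclic with $\rho=0$. If $H=\langle g,h\rangle\cong\Z^2$, right multiplication by $h-1$ gives an exact sequence
$$0\longrightarrow\Z[G/\langle g\rangle]\longrightarrow\Z[G/\langle g\rangle]\longrightarrow\Z[G/H]\longrightarrow0 .$$
By Lemma \ref{add}, $\Z[G/H]$ is also acyclic with $\rho=0$, and it has projective dimension at most 2.

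Thus $\Z[S]$ is acyclic, $\rho(\Z[S])=0$ and $\pd\Z[S]\le2$. By (F3), the trivial module is acyclic, $\rho(\Z)=-\Vol(G)/6\pi$ and $\pd\Z\le3$. Apply Lemma \ref{add} and (1) to the sequence $0\to I_S\to\Z[S]\to\Z\to0$.
\end{proof}

The next lemma is Hadamard's inequality, with its classical proof.

\begin{lem}\label{had}
Let $A$ be an $m\times m$ matrix over $\Z G$ whose rows $a_1,\dots,a_m$ have rank $m$. Then $\det A\le\prod_i\Vert a_i\Vert_2$.
\end{lem}

\begin{proof}
The operator $A$ has dense image, so it is injective by additivity of dimension. Divide the $i$-th row by $\Vert a_i\Vert_2$, and call the result $B$. The determinant is multiplicative for injective operators with dense image \cite[Theorem 3.14]{L2}, so $\det B=\det A/\prod_i\Vert a_i\Vert_2$. The spectral measure $\nu$ of $BB^*$ has total mass $m$ and no atom at 0. Its first moment is the trace of $BB^*$, which is also $m$. Therefore
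$$2\log\det B=\int\log x\;d\nu\le\int(x-1)\,d\nu=0.\qedhere$$
\end{proof}

We end the section with the hypothesis of Theorem B. Let $G$ be any lattice and $P$ a $G$-polyhedron. For $i=0,1$, let $C_i^{(2)}$ be the space of square summable $i$-chains on the $i$-cells with finite stabilizer. Vertices with finite stabilizer have bounded degree, and all edges at such a vertex have finite stabilizer. So the usual formula, with the other cells omitted, defines a bounded operator $\partial^{(2)}:C_1^{(2)}\to C_0^{(2)}$. The boundary of every face defines a vector in its kernel.

\begin{dfn}\label{full}
The polyhedron $P$ is {\bf full} if the boundaries of its faces generate a dense subspace of $\ker\partial^{(2)}$.
\end{dfn}

\noindent This condition is unchanged if $G$ is replaced by a subgroup of finite index.

\section{Proof of the logarithmic Cooper inequality.}

Until the last step of the proof of Theorem B, we assume that $G$ is torsion-free and preserves orientation. The following proposition is the main step.

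\begin{prop}\label{key}
Let $S$ be as in Lemma \ref{IS}, and let $\partial:\Z G^m\to I_S$ be onto. Let $A$ be an $m\times m$ matrix over $\Z G$ whose rows lie in $\ker\partial$ and have rank $m$. Then
$$\log\det A\ \ge\ \Vol(G)/6\pi .$$
\end{prop}

\begin{proof}
As in Lemma \ref{had}, $A$ is injective with dense image on $\ell^2(G)^m$. In particular it is injective on $\Z G^m$. So the module $Q=\Z G^m/\Z G^mA$ is acyclic, with $\pd Q\le1$ and $\rho(Q)=\log\det A$. The map $\partial$ induces an exact sequence
$$0\longrightarrow N\longrightarrow Q\longrightarrow I_S\longrightarrow0 .$$
By Lemmas \ref{add} and \ref{IS}, the module $N$ is acyclic. Since $\pd I_S\le2$, inequality (1) gives $\pd N\le1$. Hence $\rho(N)\ge0$, and
$$\log\det A=\rho(N)+\rho(I_S)\ge\Vol(G)/6\pi.\qedhere$$
\end{proof}

Let now $P$ be a $G$-polyhedron with elementary vertex stabilizers. We will extract from it a matrix $A$ with short rows. Call a cell {\it free} if its stabilizer is trivial. Let $v$ be the number of orbits of free vertices, and put $\beta=\beta(P)$. Then there are $v+\beta$ orbits of free edges. If an edge is not free, its stabilizer is infinite and has a subgroup of index at most 2 that fixes both endpoints. So the stabilizers of the two endpoints intersect nontrivially.

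\begin{lem}\label{collapse}
There is a $G$-invariant subgraph $\Delta$ of the 1-skeleton of $P$ such that:
\begin{itemize}
\item[a)] $\Delta$ contains all vertices, all edges that are not free, and exactly $v$ orbits of free edges;
\item[b)] the stabilizer of every component of $\Delta$ is isomorphic to $\Z$ or $\Z^2$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Delta_0$ be the subgraph formed by the vertices and edges that are not free.

\medskip
\noindent{\bf Case 1. $\Delta_0$ is nonempty.} Adjacent vertices $u,u'$ of $\Delta_0$ satisfy $G_u\cap G_{u'}\ne1$, so $\Fix(G_u)=\Fix(G_{u'})$. Thus $\Fix(G_u)$ is constant on each component of $\Delta_0$, and it is preserved by the stabilizer of the component. This stabilizer is nontrivial, so it is isomorphic to $\Z$ or $\Z^2$.

For one vertex in each free orbit, choose an edge that leads from it to a vertex closer to $\Delta_0$. Let $\Delta$ be the union of $\Delta_0$ and the orbits of these edges. Each added edge is free, and it determines the vertex for which it was chosen, namely its endpoint farther from $\Delta_0$. So exactly $v$ orbits are added. Every component of $\Delta$ is a component of $\Delta_0$ with trees attached, and has the same stabilizer.

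\medskip
\noindent{\bf Case 2. $\Delta_0$ is empty.} Then the 1-skeleton of $P$ is a connected regular covering, with group $G$, of a finite graph with $v$ vertices. Choose a maximal tree in this graph. The loops determined by the remaining edges map to generators of $G$, so one of these edges gives an element $g\ne1$. Let $\Delta$ be the preimage of the union of the tree and this edge. The stabilizers of its components are conjugate to $\langle g\rangle$.
\end{proof}

Collapse each component of $\Delta$ to a point in the 1-skeleton of $P$. The result is a connected graph $\Gamma$ whose vertex set $S$ satisfies the hypothesis of Lemma \ref{IS}. Its edges form $\beta$ free orbits, and $\beta\ge1$ because $G$ is not elementary. The boundary map of $\Gamma$ is a surjection
$$\partial:\Z G^\beta\longrightarrow I_S .$$
The boundary of a face $f$ of $P$ becomes a closed path in $\Gamma$ of length at most $|f|$. Let $z_f\in\ker\partial$ be the 1-chain of this path.

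\begin{lem}\label{rank}
The polyhedron $P$ is full if and only if the vectors $z_f$ have rank $\beta$. This holds if $H_1(P;\Z)=0$.
\end{lem}

\begin{proof}
We have $C_0^{(2)}=\ell^2(G)^v$ and $C_1^{(2)}=\ell^2(G)^v\oplus\ell^2(G)^\beta$, where the first summand corresponds to the free edges in $\Delta$.

We claim that the restriction of $\partial^{(2)}$ to the first summand has dense image. Let $h\in C_0^{(2)}$ be orthogonal to this image, and extend $h$ by zero to the vertices that are not free. Then $h$ is constant on each component of $\Delta$. Such a component has infinite stabilizer, so it contains either a vertex that is not free or infinitely many free vertices. In both cases the constant is zero, which proves the claim.

By additivity of dimension, this restriction is injective and $\dim\ker\partial^{(2)}=\beta$. It follows that the projection to the second summand is injective on $\ker\partial^{(2)}$. This projection sends the boundary of $f$ to $z_f$. So the closed subspace generated by the boundaries of the faces has dimension equal to the rank of the $z_f$. This proves the first statement.

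Suppose that $H_1(P;\Z)=0$. Then the boundaries of the faces generate the first homology of the 1-skeleton. This group maps onto $H_1(\Gamma;\Z)=\ker\partial$, because the subgraphs that we collapsed are connected. Thus the $z_f$ are the relations of a finite presentation of the module $I_S$. For any finite presentation, the orthogonal complement of the span of the relations is in bijection with $\operatorname{Hom}_{\Z G}(I_S,\ell^2(G))$. This space is zero because $I_S$ is acyclic. So the $z_f$ have rank $\beta$.
\end{proof}

The path around a face may run over an edge many times, and then $\Vert z_f\Vert_2$ can be much larger than $\sqrt{|f|}$. We avoid this loss by passing to embedded cycles. This is possible because the rows in Proposition \ref{key} need not generate $\ker\partial$.

\begin{lem}\label{cycles}
If $P$ is full, there are faces $f_1,\dots,f_\beta$ in distinct orbits and vectors $a_1,\dots,a_\beta\in\ker\partial$ of rank $\beta$ such that $\Vert a_i\Vert_2^2\le|f_i|$ for all $i$.
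\end{lem}

\begin{proof}
If we add to a finite family a vector outside its span, the rank increases by a positive amount, which is at most 1. By (F1) it increases by exactly 1. So Lemma \ref{rank} lets us choose faces $f_1,\dots,f_\beta$ one at a time in such a way that $z_{f_1},\dots,z_{f_\beta}$ have rank $\beta$. These faces lie in distinct orbits.

The chain $z_{f_1}$ is a sum of chains of embedded cycles of $\Gamma$, each of length at most $|f_1|$. The span of $z_{f_2},\dots,z_{f_\beta}$ has dimension $\beta-1$ and does not contain $z_{f_1}$. Hence it does not contain one of these summands, say $a_1$. Replacing $z_{f_1}$ by $a_1$ keeps the rank equal to $\beta$. Treat $z_{f_2},\dots,z_{f_\beta}$ in turn in the same way. An embedded cycle runs over each of its edges once, so $\Vert a_i\Vert_2^2$ is its length.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose first that $G$ is torsion-free and preserves orientation. By Lemma \ref{rank}, the condition $H_1(P;\Z)=0$ implies that $P$ is full. If $P$ is full, Lemma \ref{cycles} shows that $\beta\le r$. Let $A$ be the matrix with rows $a_1,\dots,a_\beta$. Proposition \ref{key} and Lemma \ref{had} give
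$$\frac{\Vol(G)}{6\pi}\le\log\det A\le\frac12\sum_{i=1}^\beta\log|f_i|\le\frac12\sum_{i=1}^\beta\log n_i .$$

In general, Selberg's lemma provides a torsion-free orientation-preserving subgroup $G'<G$ of some finite index $k$. Passing to $G'$ does not affect the hypotheses on $P$, and it multiplies the volume by $k$. An orbit of cells with finite stabilizer $H$ splits into $k/|H|$ free orbits, and infinite stabilizers stay infinite. So $\beta(P)$ is also multiplied by $k$.

Each $G$-orbit of faces splits into at most $k$ orbits under $G'$. By the first case $k\beta(P)\le kr$, and so $b\le r$. The logarithms of the $k\beta(P)$ largest perimeters for $G'$ add up to at most $k(\log n_1+\dots+\log n_b)$. Dividing the inequality for $G'$ by $k$ gives $(**)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{two}]
A two-generator subgroup of infinite index in $\pi_1(M)$ is abelian or free; see \cite[Theorem VI.4.1]{JS} and \cite[Section 3]{Sh}. The group $G=\langle x,y\rangle$ is not abelian. It is not free either, since two generators of a free group of rank 2 satisfy no nontrivial relation. So $G$ has finite index, and $\Vol(M)\le\Vol(G)$.

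Consider the graph with vertex set $G/\langle x\rangle\sqcup G/\langle y\rangle$ and edge set $G$, where the edge $g$ joins $g\langle x\rangle$ to $g\langle y\rangle$. It is connected. The relation defines a closed path of length $2k$ with successive edges $1,\ x^{a_1},\ x^{a_1}y^{b_1},\dots$ Consecutive edges are distinct because $G$ is torsion-free. So the path contains an embedded cycle of length at most $2k$.

Attach one orbit of faces along the translates of this cycle. The resulting $G$-polyhedron $P$ has $\beta(P)=1$, $C_0^{(2)}=0$ and $C_1^{(2)}=\ell^2(G)$. The chain of the cycle is a nonzero element of $\Z G$, so it has rank 1 by (F1). Hence $P$ is full, and Theorem B gives $\Vol(G)\le3\pi\log(2k)$.
\end{proof}

\section{Proof of Theorems A and C.}

The right side of $(*)$ is Theorem B applied to a polyhedron that realizes $L(G,E)$. For torsion-free groups the left side is proved in \cite{DP}. We give a direct proof that allows torsion. It is the usual construction of a nerve, as in \cite{BGLM,DP}, with one extra vertex for each component of the thin part.

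Call an element of $G$ {\it large} if it preserves orientation and its order is infinite or at least 7. Its set $\Fix(g)$ of fixed points at infinity consists of one or two points.

\begin{lem}\label{elem}
Let $H<\Isom(\Hy)$ be discrete and elementary.
\begin{itemize}
\item[a)] All large elements of $H$ have the same fixed points at infinity.
\item[b)] $H$ has a subgroup of index at most $120$ in which at most $12$ elements are not large.
\end{itemize}
\end{lem}

\begin{proof}
By the classification of discrete elementary groups, the orientation-preserving subgroup $H^+$ is of one of three types.

If $H^+$ is $A_4$, $S_4$ or $A_5$, it has no large element. In b) we take the trivial subgroup.

If $H^+$ preserves a geodesic, the elements that exchange its endpoints are involutions. The others form a subgroup of index at most 2. Those among them that are not large are rotations of order at most 6 about the geodesic, and there are at most 12 such rotations, counting the identity.

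In the remaining case $H^+$ acts on a horosphere as an infinite discrete group of Euclidean motions. Its translations form a subgroup of index at most 6, and all its other elements have order at most 6.
\end{proof}

\begin{proof}[Proof of the left side of $(*)$]
By the Margulis lemma there is $\varepsilon\in(0,\mu]$, independent of $G$, such that the elements of $G$ that move a given point less than $\varepsilon$ generate an elementary group. For a set $\xi$ of one or two points at infinity and for $s\le\varepsilon$, put
$$U_\xi(s)=\{x\in\Hy:\ d(x,gx)<s\text{ for some large }g\in G\text{ with }\Fix(g)=\xi\}.$$
This is a nested union of open tubes about a geodesic or of open horoballs, so it is open and convex. By Lemma \ref{elem} a), the sets $U_\xi(\varepsilon)$ are pairwise disjoint. If $U_\xi(\varepsilon)$ is nonempty, the stabilizer of $\xi$ belongs to $E_\mu$.

Let $K$ be the complement of the union of the sets $U_\xi(\varepsilon/2)$. Put $\delta=\varepsilon/4$ and $m_0=120\cdot12$.

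\medskip
\noindent{\bf Step 1.} {\it A point $x\in K$ is moved less than $\delta$ by at most $m_0$ elements of $G$.}

These elements generate an elementary group. If there were more than $m_0$ of them, then 13 of them, say $g_0,\dots,g_{12}$, would lie in one left coset of the subgroup given by Lemma \ref{elem} b). One of the 13 elements $g_0^{-1}g_i$ would then be large. It moves $x$ less than $2\delta=\varepsilon/2$, which contradicts $x\in K$.

\medskip
\noindent{\bf Step 2.} {\it A net in $K$.}

Let $X\subset K$ be a union of orbits such that distinct orbits are at distance at least $\delta$, and suppose that $X$ is maximal with this property. Then the open balls $B(x,\delta)$, $x\in X$, cover $K$.

Write $\omega(t)$ for the volume of a ball of radius $t$. The balls $B(x,\delta/2)$ with centers in distinct orbits have disjoint images in $\Hy/G$. By Step 1, the projection is at most $m_0$-to-one on each of them. So the number of orbits in $X$ is at most
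$$q=m_0\Vol(G)/\omega(\delta/2).$$
Step 1 also shows that a point of $\Hy$ lies in at most $m_0$ of the balls $B(x,\delta/2)$, $x\in X$. Hence at most
$$m_1=m_0\,\omega(5\delta/2)/\omega(\delta/2)$$
points of $X$ lie within $2\delta$ of a given one.

\medskip
\noindent{\bf Step 3.} {\it The nerve.}

Cover $\Hy$ by the balls $B(x,\delta)$, $x\in X$, and the nonempty sets $U_\xi(\varepsilon/2)$. All these sets are open and convex, so the nerve of the covering is contractible \cite[Corollary 4G.3]{Ha}. Its 2-skeleton $P$ is a simply connected simplicial complex. The group $G$ acts on $P$ with vertex stabilizers in $E_\mu$.

If $B(x,\delta)$ meets $U_\xi(\varepsilon/2)$, then $x\in U_\xi(\varepsilon)$, and this holds for at most one $\xi$. So a vertex that corresponds to a ball has at most $m_1$ neighbors. Every edge and every triangle has such a vertex, because the sets $U_\xi(\varepsilon/2)$ are disjoint. Thus $P$ has at most $m_1q$ orbits of edges and at most $m_1^2q$ orbits of triangles. We conclude that
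$$T(G,E_\mu)\le \frac{m_0m_1^2}{\omega(\delta/2)}\,\Vol(G),$$
where the constant depends only on $\mu$. This completes the proof of Theorem A.
\end{proof}

\begin{proof}[Proof of Theorem C]
For $k\ge3$, let $M_k$ be the complement of the two-bridge knot or link given by the continued fraction $[2,1,\dots,1,2]$ with $k$ terms. It is hyperbolic, and its standard alternating diagram has $k$ twist regions. By a theorem of D.~Futer and F.~Gu\'eritaud \cite[Theorem B.3]{GF},
$$\Vol(M_k)>2v_3k-2.7066 .$$
The numerator $p_k$ of the continued fraction is the $(k+3)$-rd Fibonacci number, so $\log p_k=k\log\phi+O(1)$. The standard presentation of $\pi_1(M_k)$ has two generators and a single relator, of length $2p_k$ \cite[Chapter 12]{BZ}.

Given a large $n$, take the largest $k$ with $2p_k\le n$. Then $k=\log n/\log\phi+O(1)$, and
$$w(n)\ge w(2p_k)\ge\Vol(M_k)\ge\frac{2v_3}{\log\phi}\log n-O(1).\qedhere$$
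\end{proof}

\section{Concluding remarks and questions.}

\begin{rem}
If all faces of $P$ are triangles, $(**)$ bounds the volume by $3\pi\log3$ times the number of orbits of edges, whatever the number of triangles. The polyhedron of Section 4 has at most a multiple of $\Vol(G)$ orbits of edges. So the volume is also comparable to the least number of orbits of edges of a simply connected triangular $G$-polyhedron with vertex stabilizers in $E_\mu$.
\end{rem}

\begin{rem}
Let $M$ be a compact orientable irreducible 3-manifold with empty or toroidal boundary, and suppose that its geometric decomposition has a hyperbolic piece. Let $\Vol(M)$ be the total volume of the hyperbolic pieces. Then $M$ is aspherical, $\pi_1(M)$ is torsion-free and residually finite, and {\rm (F1)--(F3)} hold by the same references. For a free action, only Case 2 of Lemma \ref{collapse} occurs, and Section 3 uses no further property of the group. Hence Corollary \ref{pres} holds for every finite presentation of $\pi_1(M)$.
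\end{rem}

Theorems B and C determine the order of growth of the cost of a relator, but not the coefficient. The proof of Theorem B loses in two places: it discards $\rho(N)$ in Proposition \ref{key}, and it applies Hadamard's inequality to rows that need not be orthogonal.

\begin{ques}
What is the least constant $c$ such that $\Vol(G)\le c\,L(G,E)$ for all lattices $G$? We know only that
$$4.218\ldots=\frac{2v_3}{\log\phi}\ \le\ c\ \le\ 3\pi=9.424\ldots$$
\end{ques}

The bounds $(C)$ and $(**)$ are proved by different methods, and we do not know how to combine them face by face.

\begin{ques}
Is there a constant $c'$ such that
$$\Vol(G)\le\sum_{f\in P/G}\min\{\pi(|f|-2),\ c'\log|f|\}$$
for every simply connected $G$-polyhedron $P$ with elementary vertex stabilizers and with all faces of perimeter at least 3?
\end{ques}

\end{document}
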